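# The Borcherds lift in every genus and its duality with the Kudla–Millson lift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bruinier and Funke proved that the Borcherds lift and the Kudla–Millson lift of genus one are adjoint, and asked for an extension to special cycles of higher codimension. We give this extension for every genus, signature and even lattice. In signature $(p,2)$ we obtain automorphic Green currents in every codimension. We also prove a higher-genus version of the Ehlen–Sankaran modularity theorem.

## 1. Introduction

Let $X$ be a locally symmetric space attached to $\mathrm O(p,q)$. Building on [Bo], Bruinier and Funke [BF] proved three things in genus one, that is, for cycles of codimension $q$:

- The operator $\xi$ puts weak Maass forms in duality with cusp forms.
- The singular theta lift of weak Maass forms is adjoint to the Kudla–Millson lift [KM].
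- This lift satisfies a current equation for the special cycles.

They posed the problem of constructing a Borcherds lift for the symplectic group of genus $n$, with an analogue of their space $H_k^+$ and of their duality theorem. The first obstacle is the Koecher principle, which forbids poles at the cusps when $n>1$.

The best previous results known to me are the following.

- Bruinier [Br] extended the lift to totally real fields, and Funke–Hofmann [FH] to unitary groups. Ehlen–Sankaran [ES] proved that the differences between Kudla's and Bruinier's Green functions form a modular generating series. All of these results are in genus one.
- In genus two, Garcia [G1] obtained certain $(1,1)$-currents as regularized lifts, and Westerholt-Raum [WR] constructed preimages of non-holomorphic Saito–Kurokawa lifts. Bruinier–Funke–Kudla [BFK] developed a local Whittaker theory and a $\xi$-operator on differential forms in every genus.
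- Garcia–Sankaran [GS] for $q=2$, and Christensen [C] for $q=1$, constructed currents of Kudla's type in higher codimension. These depend on an auxiliary matrix $v$, and their curvature is a Fourier coefficient of the theta kernel.

**What is new.** Theorems A and B solve the problem of [BF] for all $p,q,n$, with no restriction on the weight. For $n=1$ they recover the duality, adjointness and current theorems of [BF]. Theorem C shows that the lift is canonical for $p+q>2n+2$, and it extends [ES] to higher genus. To my knowledge all three theorems are new for every $n\ge2$.

I borrow the $\xi$-operator on forms from [BFK], truncated Poincaré series from [ES], and the logarithmic correction for singular indices from [GS]. The Thom form description of the Kudla–Millson form is due to Garcia [G2] and Branchereau [Bra].

## 2. Definitions and results

### Cycles

Let $V$ be a rational quadratic space of signature $(p,q)$, with $p,q\ge1$ and $p+q\ge3$, and let $L\subset V$ be an even lattice. Let $\Gamma\subset \mathrm{SO}_0(V_{\mathbb R})$ be a torsion-free arithmetic group preserving $L$ and acting trivially on $L^\#/L$. Let $D$ be the space of negative $q$-planes, and put $X=\Gamma\backslash D$.

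Let $E\to D$ be the oriented tautological bundle with metric $-(\,,)$. Its Euler form $e_q$ vanishes for odd $q$. For $q=2$, rotation $J$ by $\pi/2$ on $E$ defines the complex structure on $T_zD=\operatorname{Hom}(z^\perp,z)$.

We treat currents as generalized forms. Thus $\langle S,\eta\rangle=\int_XS\wedge\eta$, and $d$ and $d^c=(\partial-\bar\partial)/4\pi i$ extend the operators on smooth forms.

Fix $n\ge1$. For $x\in V_{\mathbb R}^n$ put $Q(x)=\frac12((x_j,x_k))$. Let $s_x$ be the section of $E^n$ obtained by projecting $x$ to $z$.

Suppose the span of $x$ is positive definite of dimension $r\ge0$. Then the zero set $D_x$ of $s_x$ has codimension $rq$. We co-orient it by $s_{x'}$ for a basis $x'$ of the span, taking $x'=x$ if $r=n$. Put
$$\delta(x)=\delta_{D_x}\wedge e_q^{\,n-r},\qquad \delta^\flat(x)=\delta_{D_x}\wedge e_2^{\,n-r-1}\quad(q=2,\ r<n).$$
In all other cases these currents are zero.

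An *index* is a pair $I=(T,h)$, with $h\in(L^\#/L)^n$ and $T$ symmetric, such that $T-Q(h)$ is half-integral. Put $L_I=\{x\in h+L^n:Q(x)=T\}$ and
$$Z_I=\sum_{x\in L_I}\delta(x),\qquad Z_I^\flat=\sum_{x\in L_I}\delta^\flat(x).$$
The $Z_I$ are the Kudla–Millson cycles, viewed as currents of degree $nq$ on $X$. For the index $0=(0,0)$ we have $Z_0=e_q^n$.

### Weak Maass forms of genus $n$

Put $\kappa=(p+q)/2$ and $N=n(n+1)/2$. Write $\tau=u+iv\in\mathbb H_n$, with $v$ in the cone $\mathcal C$ of positive definite matrices. Write $v=ty$ with $\det y=1$, and put $e(T\tau)=\exp(2\pi i\operatorname{tr}T\tau)$.

Let $\Gamma'=\mathrm{Mp}_{2n}(\mathbb Z)$, and let $\rho$ be its Weil representation on $W=\mathbb C[(L^\#/L)^n]$, with standard basis $\mathfrak e_h$. Let $\mathcal F$ be Siegel's fundamental domain, $\mathcal F_R=\mathcal F\cap\{t\le R\}$, and $d\mu=\det(v)^{-n-1}du\,dv$.

Let $\mathcal A^j$ be the space of smooth $W$-valued $(0,j)$-forms on $\mathbb H_n$ of weight $\kappa$ and type $\rho$. Let $\mathcal B^j$ be the space of smooth $W^*$-valued $(N,N-j)$-forms with the dual transformation law. For $\beta\in\mathcal A^j$ and $f\in\mathcal B^j$, the product $\beta\wedge f$ is an invariant top form.

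We use invariant pointwise norms. We call $\beta$ *moderate* if $|\beta|=O(t^C)$ on $\mathcal F$ for some $C$. We call $f$ *rapidly decreasing* if $\int_{\mathcal F}|f|\,t^Cd\mu<\infty$ for all $C$.

For $f\in\mathcal B^1$ define $\xi f\in\mathcal A^0$ by
$$\bar\partial f=\det(v)^\kappa\,\overline{\xi f}\,d\mu .$$

Fix a smooth compactly supported $(N-1)$-form $\alpha$ on $\{\det y=1\}$ such that, for the complex orientation,
$$dt\wedge\alpha\wedge du=dt\,dm(y)\,du$$
with $m$ a probability measure. Fix a smooth function $\chi(t)$, equal to $1$ for large $t$, such that $ty\ge1_n$ on $\operatorname{supp}\chi\times\operatorname{supp}m$.

Put $d\tau=\bigwedge_{j\le k}d\tau_{jk}$. The $\bar\partial$-closed form $e(-T\tau)\,\alpha\wedge d\tau$ is our substitute for a pole. For $I=(T,h)$ with $T\ge0$ put
$$P_I=\frac14\sum_{\gamma\in\{\text{translations}\}\backslash\Gamma'}\bigl(\chi(t)\,e(-T\tau)\,\alpha\wedge d\tau\;\mathfrak e_h^*\bigr)\big|\gamma\ \in\mathcal B^1 .$$
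The sum is locally finite, because modulo translations the seed is supported in a Siegel set. The form $\bar\partial P_I$ has compact support modulo $\Gamma'$.

Let $S_\kappa\subset M_\kappa\subset\mathcal A^0$ be the cusp forms and the holomorphic modular forms. Write $b_g(I)$ for the Fourier coefficients of $g\in M_\kappa$, and $(\,,)$ for the Petersson product.

**Definition.** $H^+$ is the space of $f\in\mathcal B^1$ such that $\xi f\in S_\kappa$ and $f-\sum a(I)P_I$ is rapidly decreasing for some finitely supported function $a$ on the indices with $T\ge0$. We call $a$ a *principal part* of $f$, and always assume that one has been chosen.

**Theorem A.**

1. For $f\in H^+$ and $g\in M_\kappa$ we have $\{g,f\}:=(g,\xi f)=\sum_I a(I)b_g(I)$.
2. A finitely supported $a$ is a principal part if and only if $\sum a(I)b_g(I)=0$ for all $g\in M_\kappa$ orthogonal to $S_\kappa$.
3. The map $\xi:H^+\to S_\kappa$ is surjective. Hence $\{\,,\}$ is a perfect pairing between $S_\kappa$ and $H^+/\ker\xi$.

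A modular form whose singular coefficients all vanish is cuspidal. So we can fix singular indices $I_j$ and a basis $g_j$ of $S_\kappa^\perp\subset M_\kappa$ with $b_{g_j}(I_k)=\delta_{jk}$. By part 2, for each $I$ with $T\ge0$ there is $f_I\in H^+$ with principal part
$$[I]-\sum_jb_{g_j}(I)[I_j].$$
For all other indices put $f_I=0$.

### The lift

In §4 we construct the Kudla–Millson theta series $\Theta_0\in\mathcal A^0$, with values in closed $nq$-forms on $X$. We also construct $\Theta_1\in\mathcal A^1$, with values in $(nq-1)$-forms, and for $q=2$ a series $\Theta_\nu\in\mathcal A^1$, with values in $(n-1,n-1)$-forms. The Kudla–Millson lift of a closed compactly supported form $\eta$ is $\Lambda_{KM}(\eta)=\langle\Theta_0,\eta\rangle$.

For $T\ge0$ put
$$\ell_T(v)=\log\frac{\det v}{\det{}'(Tv)},$$
where $\det'$ is the product of the nonzero eigenvalues. Then $\ell_T(Rv)=\ell_T(v)+(n-\operatorname{rk}T)\log R$.

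**Theorem B.** Let $f\in H^+$, and put
$$Z(f)=\sum_{I\ne0}a(I)Z_I,\qquad \Lambda(f)=(\Theta_0,\xi f)-a(0)\,e_q^n .$$

1. The regularized theta integral
$$\Phi(f)=\lim_{R\to\infty}\int_{\mathcal F_R}\Theta_1\wedge f$$
exists in $L^1_{\rm loc}(X)$. It is smooth away from the cycles occurring in $Z(f)$.
2. The form $\Lambda(f)$ is smooth, closed and harmonic, and
$$d\Phi(f)=Z(f)-\Lambda(f).$$
In particular $\Lambda(f)$ is the smooth extension of $-d\Phi(f)$ across the cycles.
3. (Adjointness.) For closed compactly supported $\eta$ we have $\Lambda_{KM}(\eta)\in M_\kappa$ and
$$\langle\Lambda(f),\eta\rangle=\{\Lambda_{KM}(\eta),f\}-a(0)\langle e_q^n,\eta\rangle=\langle Z(f),\eta\rangle .$$
4. If $q=2$, the limit of currents
$$\Phi^c(f)=\lim_{R\to\infty}\Bigl(\int_{\mathcal F_R}\Theta_\nu\wedge f-\sum_Ia(I)Z_I^\flat\int\ell_T(Ry)\,dm(y)\Bigr)$$
exists and is smooth away from the cycles. It satisfies $\Phi(f)=-d^c\Phi^c(f)$ and
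$$dd^c\Phi^c(f)+Z(f)=\Lambda(f).$$

We treat the two lifts together, using the forms $\Psi_1$ and $\nu$ of §4.

- In the *real case* (any $q$), put $\Xi=\Psi_1$ and $\Phi^\Xi=\Phi$, and read $\delta^\flat$ and $Z^\flat$ as $0$.
- In the *Hermitian case* ($q=2$), put $\Xi=\nu$ and $\Phi^\Xi=\Phi^c$.

Each $\Xi(x)$ is a $1$-form on $\mathcal C$ with values in forms on $D$. Let $\Xi^{\rm rad}(x;v)$ be its value at $v$ on the tangent vector $v$. A subscript $I$ denotes summation over $x\in L_I$. The currents of Kudla's type are
$$\mathfrak g_I(v)=\int_1^\infty\bigl(\Xi^{\rm rad}_I(tv)-(n-\operatorname{rk}T)Z_I^\flat\bigr)\frac{dt}t-\ell_T(v)Z_I^\flat .$$
The terms involving $Z_I^\flat$ are absent unless $T\ge0$. In the Hermitian case these are the currents of [GS], up to the normalization of the singular terms.

**Theorem C.** Let $n\ge2$. Let $\mathcal T$ be the space of closed compactly supported forms on $X$ whose degree (bidegree in the Hermitian case) is complementary to that of $\Phi^\Xi$. There is a subspace $\mathcal T_0\subset\mathcal T$ of finite codimension, **equal to $\mathcal T$ if $p+q>2n+2$**, such that for every $\eta\in\mathcal T_0$:

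1. The number $\langle\Phi^\Xi(f),\eta\rangle$ depends only on $\eta$ and the principal part $a$. It is independent of the choices of $f$, $\alpha$ and $\chi$.
2. The series
$$\sum_{I=(T,h)}\bigl\langle\mathfrak g_I(v)-\Phi^\Xi(f_I),\eta\bigr\rangle\,e(T\tau)\,\mathfrak e_h$$
converges to a smooth moderate Siegel modular form of weight $\kappa$ and type $\rho$, orthogonal to $S_\kappa$.

**Comparison with genus one.** For $n=1$ we have $\alpha=-1$. The map $f(\tau)\mapsto-f(\tau)d\tau$ identifies the space $H^+_{2-\kappa,L^-}$ of [BF] with $H^+$, as one sees from the Fourier expansions in [BF, §3]. It preserves $\xi$ and principal parts. Up to sign conventions, $\Phi$ and $\Phi^c$ become their two Borcherds lifts. The condition $p+q>2n+2$ becomes the condition that the input weight be negative.

For $n>1$ we impose the equation $\bar\partial^*\bar\partial f=0$ but not the gauge condition $\bar\partial^*f=0$. I do not claim that $\Phi(f)$ itself is harmonic. Theorem C(1) controls the resulting freedom in $f$.

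## 3. Proof of Theorem A

Let $\Gamma'_\infty\subset\Gamma'$ be the Siegel parabolic subgroup. Lift a principal congruence subgroup of sufficiently divisible level to $\Gamma'$, using the standard theta multiplier. This gives a normal subgroup $\Gamma_1\subset\ker\rho$ acting freely on $\mathbb H_n$. Put $Y=\Gamma_1\backslash\mathbb H_n$.

For $F\in\mathcal A^0$ write $F=\sum_Ic_I(F;v)e(T\tau)\mathfrak e_h$.

**Lemma 1.** Suppose $F\in\mathcal A^0$ and $\bar\partial F$ are moderate, and $f\in H^+$. Then, as $R\to\infty$,
$$\int_{\mathcal F_R}\bar\partial F\wedge f=\sum_Ia(I)\int c_I(F;Ry)\,dm(y)-(F,\xi f)+o(1).$$

*Proof.* If $v\ge1_n$, then $|\det(c\tau+d)|\ge1$ for every element of $\mathrm{Sp}_{2n}(\mathbb Z)$. Indeed, if $c$ has rank $r>0$, this number is at least $\det(U^tvU)$ for an integral $n\times r$ matrix $U$ of rank $r$.

So on the support of the seed of $P_I$, the function $t$ is already maximal in its orbit. The truncation therefore unfolds to $t\le R$. Derivatives in $u$ integrate to zero, and for large $R$ we get
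$$\int_{\mathcal F_R}\bar\partial F\wedge P_I=\int\!\!\int_0^R\chi(t)\,\partial_tc_I(F;ty)\,dt\,dm(y)=\int c_I(F;Ry)\,dm(y)-\int_{\mathcal F}F\,\bar\partial P_I .$$

Both $f_1=f-\sum a(I)P_I$ and $\bar\partial f_1$ are rapidly decreasing. Hence $Ff_1$ and $d(Ff_1)$ are integrable on the complete manifold $Y$. Gaffney's Stokes theorem [Ga] gives $\int\bar\partial F\wedge f_1=-\int F\bar\partial f_1$. Add these identities and use $\int_{\mathcal F}F\bar\partial f=(F,\xi f)$. ∎

We use the following standard facts about compactifications [Fr, Mu].

**(S)** The Satake compactification $Y^*$ is normal and projective, with boundary of codimension $n$. After translation by $\Gamma'$, each boundary point has a neighbourhood whose intersection with $Y$ is the quotient of an open subset of $\mathbb H_n$ by a subgroup of $\Gamma_1\cap\Gamma'_\infty$. The automorphy factor is $1$ on this group. The bundle of weight $\frac12$ extends to an ample line bundle $\lambda$ on $Y^*$. The sections of $\mathcal L=\lambda^{2\kappa}\otimes W$ are the $W$-valued holomorphic modular forms of weight $\kappa$ for $\Gamma_1$.

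**(T)** There is a smooth projective toroidal compactification $\pi:\bar Y\to Y^*$ with normal crossing boundary $D_\infty$, and $K_{\bar Y}+D_\infty=\pi^*\lambda^{2n+2}$. Take a small polydisc in which $D_\infty=\{w_1\cdots w_k=0\}$, and put $w=|w_1\cdots w_k|$. The Petersson norms of local frames of $\pi^*\lambda^{\pm1}$ are $O(|\log w|^C)$. So is $t$, evaluated at the representative in $\mathcal F$. The invariant metric is bounded by a multiple of
$$\sum_{j\le k}|dw_j/w_j|^2+\sum_{j>k}|dw_j|^2.$$

**Lemma 2.** Let $g\in S_\kappa$. Suppose $\vartheta\in\mathcal B^0$ equals $\det(v)^\kappa\bar g\,d\mu$ outside a compact set modulo $\Gamma'$, and $\int_{\mathcal F}g'\vartheta=0$ for all $g'\in M_\kappa$. Then $\vartheta=\bar\partial f_1$ for a rapidly decreasing $f_1\in\mathcal B^1$.

*Proof.* Regard $\vartheta$ as a top form on $\bar Y$ with values in $\pi^*\mathcal L^*$, and choose smooth metrics on $\bar Y$ and on this bundle. The cusp form $g$ is $O(w)$, and the density of $d\mu$ is $O(w^{-2})$. Hence $\vartheta=O(w^{-1}|\log w|^C)$, so $\vartheta\in L^s$ for all $s<2$.

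Averaging over $\Gamma'/\Gamma_1$ shows that $\vartheta$ annihilates $H^0(\bar Y,\pi^*\mathcal L)$. By Serre duality its harmonic projection vanishes. Let $\mathcal G$ be the Green operator on the compact manifold $\bar Y$. Then $f_1=\bar\partial^*\mathcal G\vartheta$ solves $\bar\partial f_1=\vartheta$.

By elliptic regularity, $f_1$ is smooth on $Y$ and lies in $W^{1,s}(\bar Y)$ for $1<s<2$. Take $s$ close to $2$. The Sobolev embedding then gives $f_1\in L^b$ for some $b>2$.

Up to a constant, $|f_1|t^Cd\mu$ is the pointwise supremum of $|\beta\wedge f_1|$ over $(0,1)$-covectors $\beta$ of invariant norm at most $t^C$. By (T), the coefficients of such $\beta$ are
$$O\Bigl(|\log w|^{C'}\sum_{j\le k}|w_j|^{-1}\Bigr).$$
This function lies in $L^{b/(b-1)}$, because $b/(b-1)<2$. Hölder's inequality gives rapid decrease. Finally, average $f_1$ over $\Gamma'/\Gamma_1$. ∎

*Proof of Theorem A.* Part 1 is Lemma 1 with $F=g$. It implies the necessity in part 2.

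Conversely, suppose $a$ satisfies the condition in part 2. Then there is $g\in S_\kappa$ with $(g',g)=\sum a(I)b_{g'}(I)$ for all $g'\in M_\kappa$. Unfolding gives $\int_{\mathcal F}g'\bar\partial P_I=b_{g'}(I)$. So Lemma 2 applies to
$$\vartheta=\det(v)^\kappa\bar g\,d\mu-\sum a(I)\bar\partial P_I.$$
The form $f=\sum a(I)P_I+f_1$ lies in $H^+$ and has $\xi f=g$.

The coefficient functionals span the dual of the finite-dimensional space $M_\kappa$. Hence every $g\in S_\kappa$ arises from some $a$ in this way, which proves part 3. ∎

## 4. The kernels

We work on $\mathcal C\times D$ and write differentials along $\mathcal C$ on the left. A subscript $j$ denotes the part of degree $j$ along $\mathcal C$. On this part the total differential is $d_{\mathcal C}+(-1)^jd$, where $d$ acts on the $D$-factor.

Let $(\,,)_z$ be the majorant at $z$. Give the trivial bundle $V_{\mathbb R}^n$ the metric $\operatorname{tr}((x,x)_zv)$. Write its trivial connection as $\nabla+S$, with $\nabla$ metric and $S$ symmetric. The connection $\nabla$ preserves $\mathcal E=E^n$, and on $\mathcal E$ it is
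$$\nabla=\nabla^E+B,\qquad Bs=\tfrac12\,s\,dv\,v^{-1}.$$
Flatness of the trivial connections on $V^n_{\mathbb R}$ and on $\mathbb R^n$ gives $\nabla^2=-S\wedge S$ and $\nabla B=0$.

We use the Mathai–Quillen construction [MQ], with the conventions of [BGV, §1.6]. In an orthonormal frame $\epsilon_j$ of $\mathcal E$, identify a skew endomorphism $A$ with $\frac12\sum(A\epsilon_j,\epsilon_k)\epsilon_j\epsilon_k\in\Lambda^2\mathcal E$. Let $\mathcal R$ be the curvature of $\mathcal E$, and let $\int^{\rm Ber}$ be the Berezin integral. Put
$$\sigma=2\sqrt\pi\,s_x,\qquad \Omega=\tfrac12|\sigma|^2+i\nabla\sigma+\mathcal R,\qquad \Psi(x)=c_0\int^{\rm Ber}e^{-\Omega}.$$
The constant $c_0$ normalizes the fibre integral of the Thom form to be $1$. The basic identities are
$$(\nabla-i\iota_\sigma)\Omega=0,\qquad d_{\rm total}\int^{\rm Ber}=\int^{\rm Ber}(\nabla-i\iota_\sigma).$$
They show that $\Psi(x)$ is closed, so
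$$d\Psi_0=0,\qquad d_{\mathcal C}\Psi_0=d\Psi_1,\qquad d_{\mathcal C}\Psi_1=-d\Psi_2.\tag{1}$$

For $q=2$ the endomorphism-valued $1$-form $JB$ is skew. Put
$$\mathcal N(x)=4\pi c_0\int^{\rm Ber}JB\,e^{-\Omega},\qquad \nu=\mathcal N_1 .$$

**Lemma 3.** For $q=2$, the form $\nu$ has type $(n-1,n-1)$ on $D$, and
$$\Psi_1=-d^c\nu,\qquad d_{\mathcal C}\nu=-(d\mathcal N_2)^{(n-1,n-1)}.\tag{2}$$

*Proof.* The derivative $\nabla^Es_x$ is complex linear. The curvature of $E$ has type $(1,1)$ and commutes with $J$. So in every term of $e^{-\Omega_0}$, the type on $D$ equals the type in $\Lambda(\mathcal E^{1,0}\oplus\mathcal E^{0,1})$. Since $JB$ takes values in $\mathcal E^{1,0}\wedge\mathcal E^{0,1}$, the form $\nu$ has the stated type.

Write $B\sigma=b_++b_-$ with $Jb_\pm=\pm ib_\pm$. Since $\nabla(JB)=0$,
$$d_{\rm total}\,\mathcal N=-4\pi c_0\int^{\rm Ber}(b_+-b_-)e^{-\Omega}.$$
In degree one along $\mathcal C$, separating types gives
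$$\bar\partial\nu=4\pi c_0\int^{\rm Ber}b_+e^{-\Omega_0},\qquad \partial\nu=-4\pi c_0\int^{\rm Ber}b_-e^{-\Omega_0}.$$
Comparing with $\Psi_1=-ic_0\int^{\rm Ber}(b_++b_-)e^{-\Omega_0}$ gives the first identity.

In degree two, $d_{\mathcal C}\nu+d\mathcal N_2$ is a multiple of $\int^{\rm Ber}(b_+^2-b_-^2)e^{-\Omega_0}$. This has only the types $(n-2,n)$ and $(n,n-2)$, which gives the second identity. ∎

All these forms are $\mathrm{SO}_0(V_{\mathbb R})$-equivariant. For $A\in\mathrm{GL}_n(\mathbb R)$, the construction also gives
$$(v\mapsto AvA^t)^*\Psi(x)=\operatorname{sgn}(\det A)^q\,\Psi(xA),\tag{3}$$
and likewise for $\mathcal N$.

Let $\natural$ denote the substitution $dv\mapsto\frac i2d\bar\tau$, entry by entry. It turns $d_{\mathcal C}$ into $\bar\partial_\tau$. Define
$$\Theta_j=\sum_{x\in(L^\#)^n}\Psi_j(x)^\natural\,e(Q(x)\tau)\,\mathfrak e_x\qquad(j=0,1),$$
and define $\Theta_\nu$ in the same way from $\nu$.

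For $z$ in a compact set and $v\ge v_01_n$, each term is bounded by a polynomial in $\operatorname{tr}v$ times $e^{-c\|x\|^2}$. The same holds for all derivatives. So these series and their $z$-derivatives are moderate, locally uniformly in $z$. By (1) and (2),
$$d\Theta_0=0,\qquad\bar\partial_\tau\Theta_0=d\Theta_1,\qquad\Theta_1=-d^c\Theta_\nu.\tag{4}$$

**Lemma 4.** The series $\Theta_0$, $\Theta_1$ and $\Theta_\nu$ have weight $\kappa$ and type $\rho$.

For $\Theta_0$ and $\Theta_1$ this goes back to [KM]. The following argument covers all three.

*Proof.* Fix $z$ and take $v=1_n$. Let $x_k$ be orthonormal coordinates on $V^n_{\mathbb R}$, with Laplacian $\Delta$. Since $\nabla x=-Sx$, we have $\nabla s_x=\sum_k x_k\theta_k$, where $\theta_k=-\sum_jS_{jk}\epsilon_j$. The identity $\nabla^2=-S\wedge S$ becomes $\mathcal R=-\frac12\sum_k\theta_k^2$. Hence
$$e^{-\Omega}=e^{-2\pi|s_x|^2}\,e^{-\Delta/8\pi}\bigl(e^{-i\nabla\sigma}\bigr).$$

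At $\tau=i1_n$ the summands are therefore the Schwartz functions
$$\varphi_P=e^{-\pi\operatorname{tr}(x,x)_z}\,e^{-\Delta/8\pi}P,$$
where $P$ is the relevant component of $c_0\int^{\rm Ber}e^{-i\nabla\sigma}$ or of $4\pi c_0\int^{\rm Ber}JB\,e^{-i\nabla\sigma}$. In degree zero this is the Kudla–Millson form.

Write $x=x^++x^-$ according to $z^\perp\oplus z$. By the Fock model of the Weil representation, an element $U$ of the double cover of $\mathrm U(n)$ acts by
$$\varphi_P\mapsto\det(U)^{(p-q)/2}\,\varphi_{P(x^+U,\,x^-\bar U)}.$$

We have $\nabla s_x=\mathfrak a\,x^++\frac12x^-dv$, where $\mathfrak a$ is the tautological $\operatorname{Hom}(z^\perp,z)$-valued $1$-form. Consider the substitution
$$(x^+,x^-,dv)\mapsto(x^+U,\ x^-\bar U,\ U^tdv\,U).$$
On both $\nabla s_x$ and $JB$ it has the same effect as the automorphism of $\Lambda\mathcal E_{\mathbb C}$ induced by right multiplication by $U$. It therefore multiplies $P$ by $\det(U)^q$.

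The total character is $\det(U)^\kappa$, and $U$ acts on antiholomorphic tangent vectors by $\zeta\mapsto\bar U\zeta\bar U^t$. This is the equivariance needed for the theta series of $\varphi_P$ on the metaplectic group to descend to a $(0,j)$-form of weight $\kappa$. That theta series has type $\rho$ by Poisson summation. By (3), the descended form is our series at every $\tau$. ∎

## 5. Asymptotics

**Lemma 5.** Fix $v_0>0$ and a test form $\eta_0$ on $D$ with compact support $K$. Let $x\in(L^\#)^n$, $T=Q(x)$ and $r=\dim\operatorname{span}x$.

(a) As $R\to\infty$,
$$\Psi_0(\sqrt R\,x)\to\delta(x),\qquad \Xi(\sqrt R\,x)\to d_{\mathcal C}\ell_T\otimes\delta^\flat(x)$$
as currents on $D$, locally uniformly in $v$. These limits may be summed over $x\in L_I$.

(b) There are $C,c>0$, independent of $x$, such that for $t\ge1$ and $v\ge v_01_n$,
$$\bigl|\langle\Xi^{\rm rad}(x;tv)-(n-r)\delta^\flat(x),\eta_0\rangle\,e(T\tau)\bigr|\le C\,t^{-1/2}(1+\operatorname{tr}v)^Ce^{-c\|x\|^2}.$$
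In the real case the pairing may be replaced by the $L^1(K)$-norm. The bound with $t=1$ also holds for $\ell_T(v)\langle\delta^\flat(x),\eta_0\rangle e(T\tau)$.

*Proof.* Choose $A\in\mathrm{GL}_n^+(\mathbb R)$ with $AA^t=v$ and $xA=(x',0)$, where $x'$ is an independent $r$-tuple. By (3) we may compute with $(x',0)$ at the point $1_n$.

Put $s'=s_{x'}$. At a zero $z$ of $s'$ we have $x'\subset z^\perp$, so the derivative $\operatorname{Hom}(z^\perp,z)\to z^r$ is onto. Thus $s'$ is transversal to the zero section.

The element $\Omega_0$ is a sum over the $n$ copies of $E$. Let $\zeta'$ and $\zeta''$ be the diagonal blocks, of sizes $r$ and $n-r$, of a tangent vector $\zeta$. Then
$$\begin{aligned}\Psi_0(x',0)&=\Psi_0(x')\wedge e_q^{n-r},\qquad \Psi_1^{\rm rad}(x',0)=\Psi_1^{\rm rad}(x')\wedge e_q^{n-r},\\ \nu(x',0)(\zeta)&=\nu(x')(\zeta')\wedge e_2^{n-r}+\operatorname{tr}(\zeta'')\,\Psi_0(x')\wedge e_2^{n-r-1}.\end{aligned}\tag{5}$$
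An off-diagonal entry $\zeta_{jk}$ with $k>r$ contributes nothing, because $e^{-\Omega_0}$ has even degree in the $k$-th copy of $\Lambda E$. Formula (5) settles the case $x=0$, so assume $r\ge1$.

(a) After replacing $x'$ by $\sqrt R\,x'$, every term is a smooth form times $R^{k/2}e^{-2\pi R|s'|^2}$. Here $k\le rq$ counts the factors $\nabla^E\sigma$. In $\Psi_1$ there is one further factor, linear in $\sqrt R\,s'$.

Near a zero of $s'$, use its orthonormal components as part of a coordinate system, and rescale them by $\sqrt R$. Only terms with $k=rq$ survive in the limit. Therefore:

- $\Psi_0(\sqrt R\,x')\to\delta_{D_x}$, by the normalization of the Thom form.
- $\Psi_1\to0$, because a Gaussian has first moment zero.
- $\nu(\sqrt R\,x')\to0$, because there $k\le2r-2$.

If $D_x\ne\emptyset$, then after our change of variables $d_{\mathcal C}\ell_T(\zeta)=\operatorname{tr}\zeta''$. So (5) gives the stated limits.

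For fixed $T$, all but finitely many $x\in L_I$ satisfy $|s_x|^2\ge c\|x\|^2$ on $K$, locally uniformly in $v$. This justifies the summation.

(b) Write $x$ as an integral matrix in a basis of $L^\#$. The product of the nonzero eigenvalues of $xx^t$ is a positive integer, so each of them is at least $\|x\|^{-2n}$. Also $x'x'^t=xvx^t\ge v_0xx^t$. Hence
$$|s'|^2\ge v_0\|x\|^{-2n}|s_{x''}|^2,$$
where $x''$ is a Euclidean orthonormal basis of the span of $x$.

Such frames $x''$ form a compact set, and every $s_{x''}$ is transversal to zero. So the volume of $\{z\in K:|s_{x''}|\le\varepsilon\}$ is $O(\varepsilon^{rq})$, uniformly in $x''$. It follows that
$$\int_Ke^{-t|s'|^2}\le C\|x\|^Ct^{-rq/2}.\tag{6}$$
On $K$ we also have
$$e^{-2\pi|s'|^2}|e(T\tau)|=e^{-\pi\operatorname{tr}((x,x)_zv)}\le e^{-c\|x\|^2}.\tag{7}$$

The definitions give the pointwise bounds
$$|\Psi_1^{\rm rad}(\sqrt t\,x')|\le C(1+\sqrt t\|x'\|)^{rq-1}\sqrt t\,|s'|\,e^{-2\pi t|s'|^2},$$
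$$|\nu^{\rm rad}(\sqrt t\,x')|\le C(1+\sqrt t\|x'\|)^{2r-2}e^{-2\pi t|s'|^2},$$
where $\|x'\|^2\le\|x\|^2\operatorname{tr}v$. Split off the factor $e^{-2\pi|s'|^2}$ and apply (7). For $t\ge2$, apply (6) to what remains; for $1\le t\le2$ the trivial bound suffices. This gives the required $L^1(K)$ bound for both forms, with $t^{-1}$ in place of $t^{-1/2}$ for $\nu$.

For the last term in (5), equations (1), (2) and part (a) give
$$\Psi_0(\sqrt t\,x')-\delta_{D_x}=dd^c\int_t^\infty\nu^{\rm rad}(\sqrt{t'}\,x')\,\frac{dt'}{t'}.$$
Move $dd^c$ onto the test form and use the bound just proved.

Finally, $\langle\delta^\flat(x),\eta_0\rangle$ is bounded, by uniform transversality. It vanishes unless $D_x$ meets $K$, and in that case (7) gives $|e(T\tau)|\le e^{-c\|x\|^2}$. We have $\det'(Tv)\ge v_0^r\det'T$, and $\det'T$ is a positive rational number with bounded denominator. So $|\ell_T(v)|\le C\log(2+\|x\|+\operatorname{tr}v)$. ∎

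## 6. Proof of Theorem B

**Convergence.** Write $f=\sum a(I)P_I+f_1$, and let $\Theta_\Xi$ be $\Theta_1$ or $\Theta_\nu$. Since $f_1$ is rapidly decreasing, $\int_{\mathcal F}\Theta_\Xi\wedge f_1$ converges together with all its $z$-derivatives. Unfolding as in Lemma 1 gives
$$\int_{\mathcal F_R}\Theta_\Xi\wedge P_I=\int\!\!\int_0^R\chi(t)\,\Xi_I^{\rm rad}(ty)\,\frac{dt}t\,dm(y).$$
By Lemma 5(b), this converges in $L^1_{\rm loc}$ in the real case. In the Hermitian case it converges as a current after subtracting $(n-\operatorname{rk}T)\log R\cdot Z_I^\flat$.

Away from the cycles, the sum of the terms with $x\ne0$ decays exponentially in $t$, with all derivatives. The term $x=0$ is smooth. This proves part 1, and the existence and smoothness in part 4.

**The current equations.** Let $\eta$ be any test form, and apply Lemma 1 to $F=\langle\Theta_0,\eta\rangle$. By (4) the left side tends to $\langle d\Phi(f),\eta\rangle$. By Lemma 5(a), $c_I(F;Ry)\to\langle Z_I,\eta\rangle$ uniformly for $y\in\operatorname{supp}m$. Hence
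$$d\Phi(f)=\sum_Ia(I)Z_I-(\Theta_0,\xi f)=Z(f)-\Lambda(f).$$

For $q=2$, the current $Z_I^\flat$ is closed and of pure type, so $d^cZ^\flat_I=0$. Then (4) gives $\Phi=-d^c\Phi^c$, and part 4 follows.

**Harmonicity.** Since $\xi f$ is a cusp form, $(\Theta_0,\xi f)$ is smooth, and it is closed by (4). Its harmonicity is known [KM′]; we recall the reason.

In the Weil representation, the Casimir operator of $\mathrm O(V)$ is a real affine function of the symplectic Casimir operator. The coefficients depend only on $n$ and $p+q$. Moving this operator onto $\xi f$ produces its eigenvalue on holomorphic vectors of weight $\kappa$. This eigenvalue is zero, because the Gaussian of a positive definite space of dimension $p+q$ is such a vector and is orthogonally invariant.

By Kuga's lemma, $(\Theta_0,\xi f)$ is harmonic. So is the invariant form $e_q^n$. This completes part 2.

**Adjointness.** If $\eta$ is closed, then $\langle\Theta_0,\eta\rangle$ is holomorphic by (4). It is moderate, so it lies in $M_\kappa$. The first equality in part 3 is Fubini's theorem. The second is the current equation applied to $\eta$. ∎

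**Corollary.** For every index $I$ there is a current $\Phi_I$ such that $Z_I-d\Phi_I$ is harmonic. It is a finite linear combination of lifts of genus at most $n$, multiplied by powers of $e_q$. For $q=2$ the same construction gives a Green current for $Z_I$ with harmonic curvature.

*Proof.* If $T$ is singular of rank $r$, a unimodular change of variables shows that $Z_I$ is zero or a cycle of genus $r$ times $e_q^{n-r}$. Multiplication by an invariant form preserves harmonicity, so induction on the genus handles these indices. For $T>0$, take the lift of $f_I$ and subtract the contributions of the singular indices $I_j$. ∎

## 7. Proof of Theorem C

Fix $\eta\in\mathcal T$ and put $\beta=\langle\Theta_\Xi,\eta\rangle\in\mathcal A^1$. To apply Lemma 5, write the pullback of $\eta$ to $D$ as the sum of the $\Gamma$-translates of a test form $\eta_0$.

**Step 1: a primitive invariant under $\Gamma'_\infty$.** Put $\beta_I=\langle\Xi_I,\eta\rangle$ and $z_I=\langle Z_I^\flat,\eta\rangle$. By (1) and (2), $\beta_I$ is a closed $1$-form on the convex set $\mathcal C$. In the Hermitian case we use here that $\eta$ is closed and of pure type.

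Let $K_I$ be a primitive of $\beta_I-z_I\,d_{\mathcal C}\ell_T$. By the definition of $\mathfrak g_I$,
$$\langle\mathfrak g_I(v),\eta\rangle=\lim_{R\to\infty}K_I(Rv)-K_I(v)-z_I\ell_T(v).$$
The limit exists by Lemma 5(b). By (3) and Lemma 5(a), the differential of $v\mapsto K_I(Rv)$ tends to zero locally uniformly. So the limit is independent of $v$. Consequently
$$d_{\mathcal C}\langle\mathfrak g_I,\eta\rangle=-\beta_I,\qquad \langle\mathfrak g_I(Ry),\eta\rangle=-z_I\ell_T(Ry)+o(1),\tag{8}$$
the second statement holding uniformly for $y$ in compact sets.

By Lemma 5(b), the series
$$G(\tau)=\sum_I\langle\mathfrak g_I(v),\eta\rangle\,e(T\tau)\,\mathfrak e_h$$
converges locally uniformly and has polynomial growth on $v\ge v_01_n$. By (8), $\bar\partial G=-\beta$ as distributions, so $G$ is smooth.

The function $G$ satisfies the transformation law for translations. For $U\in\mathrm{GL}_n(\mathbb Z)$, the law of weight $\kappa$ and type $\rho$ reads
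$$c_{(T,h)}(UvU^t)=\det(U)^q\,c_{(U^tTU,\,hU)}(v).$$
The coefficients of $G$ satisfy this, by (3) and the identity $\ell_T(UvU^t)=\ell_{U^tTU}(v)$. Thus $G$ is modular for $\Gamma'_\infty$.

**Step 2: a primitive invariant under $\Gamma'$.** Since $\beta$ is modular, every translate $G|\gamma$ with $\gamma\in\Gamma'$ is a primitive of $-\beta$. By (S), we can cover $Y^*$ by finitely many open sets $U_j$ such that some translate of $G$ descends to a section $G_j$ on $U_j\cap Y$. The cover and the elements $\gamma$ can be chosen independently of $\eta$.

The differences $G_j-G_k$ are holomorphic. They extend across the boundary, because $Y^*$ is normal and its boundary has codimension $n\ge2$. The resulting Čech cocycle defines a linear map
$$\mathcal T\longrightarrow H^1(Y^*,\mathcal L).$$
Let $\mathcal T_0$ be its kernel. It has finite codimension, since $Y^*$ is projective.

By (T), we have $K_{Y^*}=\lambda^{2n+2}$ and $K_{\bar Y}=\pi^*K_{Y^*}-D_\infty$. Hence $Y^*$ is log canonical. Fujino's vanishing theorem [Fu, Theorem 1.2] says that on a projective log canonical variety, $H^j(K+A)=0$ for every $j>0$ and every ample Cartier divisor $A$. If $p+q>2n+2$, take $A=\lambda^{p+q-2n-2}$. This gives $H^1(Y^*,\mathcal L)=0$, so $\mathcal T_0=\mathcal T$.

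Now let $\eta\in\mathcal T_0$. After correcting the $G_j$ by holomorphic sections, they glue on $Y$. Averaging over $\Gamma'/\Gamma_1$ gives $F\in\mathcal A^0$ with $\bar\partial F=-\beta$.

The difference $G-F$ is holomorphic and modular for $\Gamma'_\infty$. Koecher's argument uses only this invariance. It gives
$$G-F=\sum_{I:\,T\ge0}k(I)\,e(T\tau)\,\mathfrak e_h ,$$
and this series is bounded on $v\ge v_01_n$. Hence $F$ is moderate.

Adding a combination of the $g_j$ to $F$, we arrange that $k(I_j)=0$ for all $j$. Adding a cusp form, we also arrange that $F\perp S_\kappa$. Nothing in this construction involves $f$, $\alpha$ or $\chi$.

**Step 3: identification of the coefficients.** Apply Lemma 1 to $F$ and any $f\in H^+$. We have $(F,\xi f)=0$ and $c_I(F;v)=\langle\mathfrak g_I(v),\eta\rangle-k(I)$. With (8) this gives
$$\int_{\mathcal F_R}\beta\wedge f=\sum_Ia(I)\Bigl(k(I)+z_I\int\ell_T(Ry)\,dm(y)\Bigr)+o(1).$$
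By the definition of the regularized lift,
$$\langle\Phi^\Xi(f),\eta\rangle=\sum_Ia(I)\,k(I).$$
This proves part 1. Since $k(I_j)=0$, it also gives $\langle\Phi^\Xi(f_I),\eta\rangle=k(I)$. The series in part 2 is therefore $G-(G-F)=F$. ∎
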